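\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\eps{\varepsilon}

\begin{document}
\title{Finitary weak isomorphisms between Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over any countable nonamenable group, every nontrivial Bernoulli shift admits a finitary factor map onto every Bernoulli shift with countable base. When the target base is finite, the number of coordinates that the map inspects can be given exponential tails, and this is best possible.
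\end{abstract}

\section{Introduction}

Over a nonamenable group, a factor map can turn a small amount of randomness into a large amount. We ask whether this can be done by an algorithm that looks at finitely many input symbols for each output symbol, and how many it needs. We begin with the definitions.

Let $G$ be a countable group with identity $e$ and let $(K,\kappa)$ be a standard probability space. The {\em Bernoulli shift} $(G,K^G,\kappa^G)$ is the action $(gx)(f)=x(g^{-1}f)$ on the product space. We call it {\em nontrivial} unless $\kappa$ is a point mass. A {\em factor map} is an equivariant measurable map, defined almost everywhere, that carries one invariant measure to another. Systems that factor onto each other are {\em weakly isomorphic}.

Let $L$ be countable (possibly finite). A factor map $\Phi:K^G\to L^G$ is {\em finitary} if $\Phi(x)(e)$ is computed by a procedure that inspects distinct coordinates $x(g_1),\ldots,x(g_N)$ one at a time and halts almost surely. Each decision of the procedure is a Borel function of the values already seen. For finite alphabets this is the usual notion of continuity off a null set. We say that $\Phi$ has {\em exponential tails} if the procedure can be chosen so that
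$$\kappa^G(N>n)\le Ce^{-cn}\quad\text{for all } n,\qquad\text{and}\qquad g_i\in\{e,g_1,\ldots,g_{i-1}\}E_0\quad\text{for all } i,$$
for some $C,c>0$ and some finite {\em step set} $E_0\subset G$. If $G$ is finitely generated, the coding radius $\max_i|g_i|$ then has exponential tails as well.

We will prove:
\begin{thm}\label{thm:main}
Let $G$ be any countable nonamenable group. Then every nontrivial Bernoulli shift over $G$ admits a finitary factor map onto every Bernoulli shift over $G$ with countable base. If the base of the target is finite, the map can be chosen to have exponential tails.
\end{thm}

In particular, all nontrivial Bernoulli shifts over $G$ with countable bases are finitarily weakly isomorphic. This property characterizes nonamenability, because factor maps over amenable groups cannot increase entropy [OW87]. The tail bound is optimal up to the constants. For example, let $\kappa=(1/2,1/2)$ and let the target base be $(1/3,2/3)$. Since $1/3$ is not dyadic, $N$ is unbounded, and hence $\kappa^G(N>n)\ge 2^{-n}$ for every $n$.

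Three further results complete the picture. The first determines exactly when exponential tails are possible. For a probability measure $\lambda$ on a countable set and $0<\alpha<1$, put
$$Z_\alpha(\lambda)=\sum_l\lambda(l)^\alpha\in[1,\infty].$$
Call $\lambda$ {\em light} if $Z_\alpha(\lambda)<\infty$ for some $\alpha<1$.

\begin{thm}\label{thm:tails}
Let $G$ be countable and nonamenable, let $K,L$ be countable, and let $\kappa$ be nontrivial and light. There is a factor map with exponential tails from $(G,K^G,\kappa^G)$ onto $(G,L^G,\lambda^G)$ if and only if $\lambda$ is light.
\end{thm}

The second says that a finitary map need not know the bias of its input. Let $\mu_p$ be the product measure on $\{0,1\}^G$ under which each coordinate equals $1$ with probability $p$.

\begin{thm}\label{thm:universal}
Let $G$ be countable and nonamenable and let $(L,\lambda)$ be a countable probability space. There is a single procedure which, for every $p\in(0,1)$, defines a finitary factor map from $(G,\{0,1\}^G,\mu_p)$ onto $(G,L^G,\lambda^G)$.
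\end{thm}

We claim no tail bound for this procedure. If $\lambda$ is light and $p$ is restricted to a compact subinterval of $(0,1)$, then our proof does give a single procedure with exponential tails.

The third allows the source to have an uncountable base, such as $[0,1]$, and allows the target to be a dependent process.

\begin{thm}\label{thm:same}
All nontrivial Bernoulli shifts over a countable nonamenable group $G$ have the same finitary factors. That is, if $L$ is countable and an invariant measure on $L^G$ is a finitary factor of one Bernoulli shift, then it is a finitary factor of every nontrivial Bernoulli shift.
\end{thm}

Here is the background. Ornstein and Weiss [OW87] found a factor map from the $2$-shift onto the $4$-shift over the free group of rank $2$. Ball [Ba05] showed that over each nonamenable group some Bernoulli shift with finite base factors onto all the others. Bowen [Bo11] proved that all nontrivial Bernoulli shifts are weakly isomorphic when $G$ contains a nonabelian free group. In [Bo19] he extended this to all nonamenable groups, and that is the closest earlier result. Its proof passes through a measurable action of a free group obtained from infinite percolation clusters, and it provides measurable factor maps. Theorem \ref{thm:main} strengthens it. Our proof uses no free groups, measurable or otherwise, and no Ornstein theory.

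Finitary codes over $\Z$ were constructed by Keane and Smorodinsky, first for decreasing entropy [KS77] and then for equal entropies [KS79]. Harvey, Holroyd, Peres and Romik [HHPR07] obtained exponential tails when entropy decreases, with a code that needs to know only the alphabet and a bound on the entropy gap. Seward [Se22] proved that finite bases of equal entropy give finitarily isomorphic shifts over every countably infinite group. Meyerovitch and Spinka [MS22] showed that, over an amenable group, a finite-valued finitary factor of a Bernoulli shift is a finitary factor of one whose base is finite and has only slightly larger entropy. Theorem \ref{thm:same} is the nonamenable counterpart of their result.

Entropy-increasing finitary maps were available in special cases. If $G$ contains a nonabelian free group, one can run the argument of [Bo11] with the codes of Keane and Smorodinsky. Over any nonamenable group, the duals of Bartholdi's linear cellular automata [Ba19] give such maps for certain large uniform bases depending on the group. On the topological side, Dong and Dong [DD26], adapting a construction of Salo, map the full $2$-shift over any nonamenable group continuously onto every full shift with finite alphabet. They do not assert that Bernoulli measures are preserved.

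The proof has two halves. In section \ref{sec:small} we produce, from any nontrivial source, every base $\nu$ for which $Z_\alpha(\nu)$ is close enough to $1$. In section \ref{sec:large} we produce any light base from such a $\nu$. There a sparse random hash gives a process with a large alphabet that is nearly independent, and rare local corrections make it exactly independent. The theorems are deduced in section \ref{sec:weak}.

{\bf Sources of the methods}. Markers and skeletons come from [KS77], and the extraction of fair bits is von Neumann's [vN51]. The plan of extracting bits, transporting them and feeding them to a simulator follows [HHPR07] and [Sp20]. Our simulator is a variant of that of Knuth and Yao [KY76]. The comparison between the expansion of a ball and the logarithm of its size is also exploited in [Ba19] and [DD26], and sparse objects of long range are used in [Bo19]. The hash is a standard small-bias construction, compare [AGHP92]. Lemma \ref{lem:expansion} is a cluster expansion in the manner of [KP86] and [Do96], and the corrections are in the spirit of Kalikow's decomposition [Ka90]. Lemma \ref{lem:timar} uses Tim\'ar's iteration from [Ba05], and lemma \ref{lem:discrete} uses Skorokhod's sampling construction [Sk56].

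\section{Small bases from markers}\label{sec:small}

In this section and the next, $G$ is finitely generated and nonamenable. By F{\o}lner's criterion there is a finite symmetric generating set $B\ni e$ such that $|FB|\ge2|F|$ for every finite $F\subset G$. A {\em ball} is a set $B^r$ with $r\ge1$. Put $d=2\log_2|B|$. Taking $r=\lceil\log_2 t\rceil$ shows that for every real $t\ge2$ there is a ball $S$ with
\begin{equation}\label{eq:ball}
|S|\le t^d\qquad\text{and}\qquad |FS|\ge t|F|\quad\text{for all finite }F\subset G.
\end{equation}
For a ball $E$, the terms {\em $E$-path}, {\em $E$-connected} and {\em $E$-component} refer to the graph joining each $g$ to the other points of $gE$. A given point lies in at most $|E|^{2j}$ sets that are $E$-connected and have size $j$, as one sees by walking around a spanning tree. A {\em block map} is an equivariant Borel map whose value at $e$ depends on a fixed finite set of coordinates.

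We first need finite sets that overlap their translates very little.

\begin{lem}\label{lem:overlap}
Let $C\subset G$ be finite and nonempty, let $v\notin CC^{-1}C$ and put $C'=C\cup\{v\}$. Then $|fC'\cap C'|\le\max(2,|fC\cap C|)$ for all $f\ne e$.
\end{lem}
\begin{proof}
Count the pairs $(c,c')$ in $C'$ with $c=fc'$. At most two of them involve $v$. If some pair does not involve $v$ then $f\in CC^{-1}$, and then no pair involves $v$, because $v\notin fC\cup f^{-1}C$.
\end{proof}

Fix $s\in B\setminus\{e\}$ and put $J=\{e,s\}$. Adding two points to $B^2$ as in the lemma gives a set $C$ with $|C\setminus fC|\ge2$ for all $f\ne e$. Let $W$ be a ball containing $CC^{-1}C$.

\begin{defn}
An element $g$ is a {\em marker} of $x\in\{0,1\}^G$ if
$$x(g)\ne x(gs),\qquad x=1\text{ on }g(C\setminus J),\qquad x=0\text{ on }g(W\setminus C).$$
Let $M$ be the set of markers. The {\em bit} of a marker $g$ is $x(g)$. The {\em skeleton} $z$ is obtained from $x$ by setting $(x(g),x(gs))=(0,1)$ at every marker $g$.
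\end{defn}

\begin{lem}\label{lem:markers}
The skeleton is well defined and determines $M$. If $x$ has law $\mu_p$ with $0<p<1$, then given $z$ the bits of the markers are independent and fair. Moreover, for finite sets $F\subset F'$,
\begin{equation}\label{eq:markers}
\P(F'\subset M)\le 2^{-|F'\setminus F|}\,\P(F\subset M).
\end{equation}
\end{lem}
\begin{proof}
We claim that $gJ\cap hW=\emptyset$ for distinct markers $g,h$. Suppose not. The set $hW$ is $B$-connected and has more than two points, so it contains a point $v\in gJB\setminus gJ\subset g(C\setminus J)$. Then $x(v)=1$, which forces $v\in hC$. Hence $h^{-1}g\in CC^{-1}$ and $gC\subset hW$. So $x$ vanishes on $gC\setminus hC$, a set with at least two points. But $x$ has only one zero in $gC$. This proves the claim.

Now exchange $x(g)$ and $x(gs)$ for all $g$ in some subset of $M$. By the claim, every old marker is still a marker. By the claim applied to the new configuration, any other marker $h$ of it has $hW$ disjoint from the exchanged pairs, so it was a marker already. Thus the marker set does not change, and $z$ has marker set $M$. For each $g$, the involution that makes the exchange at $g$ when $g\in M$ preserves $\mu_p$ and $z$, and flips only the bit of $g$. This gives the conditional law of the bits.

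If $\P(F'\subset M)>0$, then by the claim the pairs $gJ$ for $g\in F'\setminus F$ are disjoint from each other and from $FW$. Each carries two different symbols with probability $2p(1-p)\le1/2$. This gives (\ref{eq:markers}).
\end{proof}

For theorem \ref{thm:universal} we will need infinitely many separate supplies of bits. Choose $v_1,v_2,\ldots$ so that $W,v_1W,v_2W,\ldots$ are pairwise disjoint, and put
$$M_k=\{g\in M:\ gv_1,\ldots,gv_{k-1}\in M,\ gv_k\notin M\}.$$
The sets $M_k$ are disjoint. For the rest of the section, fix $k\ge1$, a compact interval $I\subset(0,1)$ and $\alpha\in(0,1)$. The event $e\in M_k$ depends on a finite set of coordinates $W_k$, and its probability is at least some $\rho>0$ for all $p\in I$.

The next lemma gathers the bits into large packets at only a polynomial cost in density.

\begin{lem}\label{lem:depots}
There is $c>0$ such that the following holds for all large $n$. There is a block map which, given $M$, selects a set $\Lambda\subset G$ of {\em depots} and assigns to the depots pairwise disjoint ordered lists of $2n$ elements of $M_k$, in such a way that
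$$\P(\Lambda\cap F=\emptyset)\le\exp(-n^{-c}|F|)\qquad\text{for all finite }F\subset G\text{ and all }p\in I.$$
\end{lem}
\begin{proof}
Choose an ordered set $A$ of size $n^2$ such that the sets $aW_k$, $a\in A$, are disjoint. Then $|A\cap M_k|$ is binomial with mean at least $\rho n^2$, so $\P(|A\cap M_k|<2n)\le e^{-n}$ for large $n$. Let $j=\lceil\log_2(8n^4)\rceil$. Using lemma \ref{lem:overlap}, choose a set $V$ of size $j$ such that the sets $vW$, $v\in V$, are disjoint and $|fV\cap V|\le2$ for $f\ne e$.

Call $g$ a {\em candidate} if $gV\subset M$. Call $g$ a depot if it is a candidate, no other point of $gAA^{-1}$ is a candidate, and $|gA\cap M_k|\ge2n$. The sets $gA$ are disjoint for distinct depots. Assign to $g$ the first $2n$ points of $gA\cap M_k$. By (\ref{eq:markers}),
$$\P(e\in\Lambda)\ge\P(V\subset M)\big(1-n^42^{-(j-2)}\big)-e^{-n}\ge\rho^j/2-e^{-n}\ge n^{-c'}$$
for a constant $c'$ and all large $n$. The event $e\in\Lambda$ depends only on the coordinates in $AA^{-1}VW\cup AW_k$, of which there are at most $n^5$ for large $n$. So every finite $F$ contains at least $n^{-10}|F|$ points $g$ for which the events $g\in\Lambda$ are independent. Take $c=c'+10$.
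\end{proof}

Next we describe a simulator whose running time does not depend on the distribution being simulated. Let $1\le m<Q$ be integers. Call a {\em digit} $i\in\{1,\ldots,Q\}$ {\em bad} if $i\le m$ and {\em good} otherwise. A {\em word} is a finite, possibly empty, sequence of bad digits followed by one good digit. Let $(\Omega,\omega)$ be the space of words, where a word of length $j$ has mass $Q^{-j}$. Thus $\omega$ is the law of a sequence of independent uniform digits stopped at its first good digit.

\begin{lem}\label{lem:words}
If $\pi$ is a probability measure on a countable set and $Q^\alpha Z_\alpha(\pi)\le m$, then $\pi$ is the image of $\omega$ under some map.
\end{lem}
\begin{proof}
We label the words in order of length. Suppose that those of length less than $j$ have been labelled, and that for each symbol $a$ the words labelled $a$ have total mass $\pi(a)-r(a)$ with $r(a)\ge0$. Then $\sum_ar(a)=(m/Q)^{j-1}$. Since $t-\lfloor t\rfloor\le t^\alpha$ for $t\ge0$, and $Z_\alpha(\pi)\ge1$,
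$$\sum_a\lfloor Q^jr(a)\rfloor\ \ge\ Qm^{j-1}-Q^{\alpha j}Z_\alpha(\pi)\ \ge\ (Q-m)m^{j-1}.$$
The right side is the number of words of length $j$. So these can be labelled using each $a$ at most $\lfloor Q^jr(a)\rfloor$ times, and the induction continues. In the end each $a$ receives mass at most $\pi(a)$. The masses sum to $1$, so equality holds.
\end{proof}

We now fix the parameters. For large $n$ put $Q=2^n$ and $m=\lceil2Q^\alpha\rceil<Q$. The $2n$ bits of a depot encode two digits, its {\em primary} digit and its {\em reserve}. Given $z$, all these digits are independent and uniform. By (\ref{eq:ball}) choose balls $U,U'$ with
$$|FU|\ge n^{c+1}|F|,\qquad |FU'|\ge(2|U|+2)|F|\qquad\text{for all finite }F,$$
and with sizes bounded by a polynomial in $n$. Put $R=U'U$ and $E=R^2$.

Call $g$ an {\em orphan} if $gU$ contains no depot. By lemma \ref{lem:depots}, all points of $F$ are orphans with probability at most $e^{-n|F|}$. Let $D$ be the set consisting of the orphans and of the depots that have at least one bad digit. Conditioning on $z$ gives, for $p\in I$,
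\begin{equation}\label{eq:sparse}
\P(F\subset D)\le\E\prod_{g\in F}\big(1_{\{g\text{ is an orphan}\}}+2m/Q\big)\le\delta^{|F|},\qquad\delta:=e^{-n}+2m/Q.
\end{equation}
As $n$ grows, $\delta$ decays exponentially while $|E|$ grows at most polynomially. Fix $n$ such that
\begin{equation}\label{eq:peierls}
2|E|^2\delta^{1/2}\le1/2.
\end{equation}
Then for $p\in I$ all $E$-components of $D$ are almost surely finite.

\begin{defn}\label{defn:allocation}
The {\em agents} are the depots and the orphans. They read digits in the following process, called the {\em allocation}. An agent is {\em satisfied}, and stops reading, as soon as it has read a good digit. Fix a sequence $u_1,u_2,\ldots$ in which each element of $G$ occurs infinitely often.

At time $0$ each depot reads its primary digit. Let $D_0$ be the set of agents that are then unsatisfied. At time $t\ge1$ each unsatisfied agent $a$ considers $h=au_t$. It reads the reserve of $h$ provided that
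\begin{itemize}
\item $h$ is a depot whose reserve has not yet been read, and
\item $h\in a'R$ for some $a'$ joined to $a$ by an $E$-path in $D_{t-1}$ of length at most $t$ (possibly $a'=a$).
\end{itemize}
Let $D_t$ be the union of $D_{t-1}$ with the set of depots whose reserves were read at time $t$ and were bad.
\end{defn}

At any time distinct agents consider distinct points, so no digit is read twice. For each $t$, the state of the allocation at time $t$ is given by a block map of $x$. Note that $D_t\subset D$.

\begin{lem}\label{lem:allocation}
\begin{enumerate}
\item If $p\in I$ then almost surely every agent is eventually satisfied. Given $z$, the words read by the agents are independent with law $\omega$.
\item Let $p\in(0,1)$ be arbitrary, and let $w$ have law $\omega^G$ and be independent of $z$ and the bits of $M_k$. Stop the allocation at a fixed time, and let each unsatisfied agent $a$ append $w(a)$ to the digits it has read. Given $z$, the resulting words are independent with law $\omega$.
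\end{enumerate}
\end{lem}
\begin{proof}
Let $p\in I$ and suppose that an agent $a$ is never satisfied. Let $T$ be its $E$-component in $\bigcup_tD_t$. Almost surely $T$ is finite, so every reserve in $TR$ is eventually read, by $a$ if by no one else. Since $E=RR^{-1}$, every agent that reads one of these reserves belongs to $T$. The bad reserves in $TR$ therefore sit at points of $T$, and the good ones satisfy distinct agents of $T$. Hence $|\Lambda\cap TR|\le2|T|$.

On the other hand, all orphans lie in $D_0$, so $TU'\setminus T$ contains no orphan. This set has at least $(2|U|+1)|T|$ points, and each of them lies in $hU$ for some depot $h\in TR$. Hence $|\Lambda\cap TR|>2|T|$, a contradiction.

Now let $p$ be arbitrary and condition on $z$. Which agent reads which digit at time $t$ is determined by the digits read earlier. By induction on $t$, the unread digits are independent and uniform given the history. So the history has the same law as in a modified process, in which each agent owns a private sequence of independent uniform digits, and each digit it reads takes the next value of that sequence. In the modified process, the word of a satisfied agent is its private sequence stopped at the first good digit. This proves (1). At a fixed time the unread parts of the private sequences are independent and uniform given the history. Appending the words $w(a)$ thus has the same effect in law as letting each unsatisfied agent read on privately. This proves (2).
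\end{proof}

\begin{prop}\label{prop:small}
There is $\eta>0$, depending only on $G,k,I,\alpha$, with the following property. If $\nu$ is a probability measure on a countable set and $Z_\alpha(\nu)\le1+\eta$, then there is a map $\Xi$ which is a finitary factor map from $\mu_p$ onto $\nu^G$ for every $p\in I$. If $\Psi$ is any factor map with exponential tails defined on the shift with base $\nu$, then $\Psi\circ\Xi$ has exponential tails, uniformly for $p\in I$.
\end{prop}
\begin{proof}
Define $\eta$ by $(1+\eta)^{|U|}=2$. Order $U$ with $e$ first. Attach each orphan to itself, and attach every other $g$ to the depot $gu$ with $u\in U$ least. The points attached to an agent $a$ form its {\em cell} $aU_a$, where $U_a\subset U$. The cells partition $G$ and are determined by $z$.

For each $A\subset U$ we have $Z_\alpha(\nu^A)=Z_\alpha(\nu)^{|A|}\le2$. By lemma \ref{lem:words} we may fix a map $f_A$ that takes $\omega$ to $\nu^A$. If the agent $a$ reads the word $w_a$, set
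\begin{equation}\label{eq:Xi}
\Xi(x)(au)=f_{U_a}(w_a)(u),\qquad u\in U_a.
\end{equation}
This map is equivariant, and by lemma \ref{lem:allocation} its output has law $\nu^G$, even given $z$.

Let $T$ be an $E$-component of $D$. Agents in $T$ read reserves only in $TR$, no other agent reads there, and the bad reserves in $TR$ lie in $T$. So the history of the agents in $T$ is determined by the agents and digits in $TR$. An agent outside $D$ reads only its primary digit. Hence there is a ball $H$ such that $\Xi(x)(g)$ can be computed as follows. Inspect $gH$ to find the agent $a\in gU$ of $g$, its cell and its digits. If $a\in D$, explore the $E$-component $T$ of $a$ in $D$ point by point, inspecting $TH$. This shows that $\Xi$ is finitary, with a finite step set.

Now run the procedure for $\Psi$, answering its queries in this way. The combined procedure has a finite step set. Let $H_0$ be a ball containing $U$ and the step set of $\Psi$. Let $A_0$ be the union of $H_0$ and the sets $gH_0$, where $g$ ranges over the queries of $\Psi$. Then $A_0$ is $B$-connected, and $\P(|A_0|>j)$ decays exponentially in $j$. Let $A_1$ be the union of $A_0$ with the $E$-components of $D$ that meet it. The combined procedure inspects only $A_1H$. If $|A_1|\ge j$ and $|A_0|\le j/2$, then $A_1$ has an $E$-connected subset of size $j$ that contains $e$ and has at least half of its points in $D$. By (\ref{eq:sparse}) and (\ref{eq:peierls}),
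$$\P(|A_1|\ge j)\le\P(|A_0|>j/2)+|E|^{2j}2^j\delta^{j/2}\le\P(|A_0|>j/2)+2^{-j}.$$
The right side decays exponentially and does not depend on $p$.
\end{proof}

\section{Large bases from hashing}\label{sec:large}

In this section we construct a base $\nu$ with $Z_\alpha(\nu)$ close to $1$ whose shift factors onto a prescribed shift with light base. It will be a product $\nu_1\times\nu_2\times\nu_3\times\nu_4$, so the input consists of four independent layers. From the previous section we keep only the notation of its first paragraph.

Let $0<\eps<1/2$ be small. By (\ref{eq:ball}) choose a ball $S=\{s_1,\ldots,s_{|S|}\}$ with $|S|\le\eps^{-2d}$ and $|FS|\ge\eps^{-2}|F|$ for all finite $F$. Choose a prime $q$ with $2|S|\le q\le4|S|$, and put
$$E=S^2,\qquad\Delta=|E|,\qquad\gamma=16\Delta^3q\,e^{-1/(2\eps)}.$$
As $\eps\to0$ we have $q\to\infty$. Both $q$ and $\Delta$ are bounded by powers of $1/\eps$, while $\gamma$ tends to $0$ faster than any power of $\eps$. We assume that $\Delta^2\gamma<1$.

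Let $\nu_1$ be the law of a pair in $\F_q^2$ which is uniformly random with probability $\eps$ and is $(0,0)$ otherwise. Let $(a(v),b(v))_{v\in G}$ have law $\nu_1^G$, and define
$$Y(g)=\sum_{i=1}^{|S|}b(gs_i)\,a(gs_i)^i\in\F_q.$$
For $\theta:G\to\F_q$ of finite support, write $\chi_\theta(y)=\exp\big(2\pi\sqrt{-1}\sum_g\theta(g)y(g)/q\big)$.

\begin{lem}\label{lem:hash}
If $\theta$ has support $T$ then $0\le\E\chi_\theta(Y)\le e^{-|T|/(2\eps)}$. Moreover, $\E\chi_\theta(Y)$ is the product of the corresponding expectations for the restrictions of $\theta$ to the $E$-components of $T$.
\end{lem}
\begin{proof}
We have $\sum_g\theta(g)Y(g)=\sum_vb(v)f_v(a(v))$, where $f_v(X)=\sum_i\theta(vs_i^{-1})X^i$. The polynomial $f_v$ is nonzero exactly when $v\in TS$, and then it has $r_v\le|S|\le q/2$ roots in $\F_q$. Averaging over $b(v)$ first gives
$$\E\chi_\theta(Y)=\prod_{v\in TS}\big(1-\eps+\eps r_v/q\big)\le(1-\eps/2)^{|TS|}\le e^{-|T|/(2\eps)}.$$
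The second assertion holds because $T_1S\cap T_2S=\emptyset$ for distinct components $T_1,T_2$.
\end{proof}

Let $\cP$ be the family of finite $E$-connected sets containing $e$. The next lemma expresses the failure of $Y$ to be independent and uniform as a sum of very small local terms.

\begin{lem}\label{lem:expansion}
There are functions $c_P:\F_q^P\to[-\gamma^{|P|},\gamma^{|P|}]$, for $P\in\cP$, such that for every finite $F\subset G\setminus\{e\}$ and every $y\in\F_q^G$,
\begin{equation}\label{eq:expansion}
\P\big(Y(e)=y(e)\ \big|\ Y|_F=y|_F\big)=\frac1q\Big(1+\sum_{P\in\cP,\ P\subset F\cup\{e\}}c_P(y|_P)\Big).
\end{equation}
The sum of $c_P$ over the value at $e$, with the other values fixed, is zero.
\end{lem}
\begin{proof}
Fix $y$. For finite $T\subset G$ let $\zeta(T)$ be the sum of $\overline{\chi_\theta(y)}\,\E\chi_\theta(Y)$ over all $\theta$ with support exactly $T$. By lemma \ref{lem:hash}, $\zeta$ is multiplicative over $E$-components and $|\zeta(T)|\le(qe^{-1/(2\eps)})^{|T|}$. Introduce complex variables $t_g$ with $|t_g|\le2/\gamma$, and write $t^T=\prod_{g\in T}t_g$. Then $|\zeta(T)t^T|\le(8\Delta^3)^{-|T|}$. For finite $F\subset G$ put
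$$\Theta_F(t)=\sum_{T\subset F}\zeta(T)t^T.$$
By Fourier inversion, $\Theta_F(1)=q^{|F|}\,\P(Y|_F=y|_F)$.

We show by induction on $|F|$ that $\Theta_F\ne0$ and
\begin{equation}\label{eq:ratio}
\big|\Theta_{F\cup\{g\}}/\Theta_F-1\big|\le1/(2\Delta)\qquad\text{for }g\notin F.
\end{equation}
Since $\Theta_\emptyset=1$, the nonvanishing follows from (\ref{eq:ratio}) for smaller sets. Sorting the terms by the component of $g$ gives
$$\Theta_{F\cup\{g\}}-\Theta_F=\sum_T\zeta(T)t^T\,\Theta_{F\setminus TE},$$
where $T$ ranges over the $E$-connected sets with $g\in T\subset F\cup\{g\}$. The set $F$ is obtained from $F\setminus TE$ by adding at most $\Delta|T|$ points. So the induction hypothesis yields
$$|\Theta_{F\setminus TE}/\Theta_F|\le\big(1-1/(2\Delta)\big)^{-\Delta|T|}\le2^{|T|}.$$
The left side of (\ref{eq:ratio}) is thus at most $\sum_{j\ge1}\Delta^{2j}2^j(8\Delta^3)^{-j}\le1/(2\Delta)$, as required.

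For finite $F\not\ni e$ put $f_F=\Theta_{F\cup\{e\}}/\Theta_F-1$, and for finite $P\ni e$ put
$$C_P=\sum_{F\subset P\setminus\{e\}}(-1)^{|P|-1-|F|}f_F.$$
By M\"obius inversion, $f_F=\sum_{e\in P\subset F\cup\{e\}}C_P$. Suppose some $h\in P$ lies outside the $E$-component of $e$ in $P$. Then multiplicativity gives $f_{F\cup\{h\}}=f_F$ for $F\subset P\setminus\{e,h\}$, so $C_P=0$. Hence only sets $P\in\cP$ contribute.

The function $C_P$ is holomorphic in the variables $(t_g)_{g\in P}$ on the polydisc of radius $2/\gamma$, and $|C_P|\le2^{|P|}$ there. It vanishes when $t_e=0$, because every $f_F$ does. It vanishes when $t_h=0$ for some other $h\in P$, because then $f_{F\cup\{h\}}=f_F$. So $C_P/t^P$ is holomorphic, and the maximum principle in each variable gives $|C_P(1)|\le2^{|P|}(\gamma/2)^{|P|}=\gamma^{|P|}$.

Set $c_P(y|_P)=C_P(1)$. The number $1+f_F(1)$ is $q$ times the left side of (\ref{eq:expansion}). This proves (\ref{eq:expansion}). It also shows that each $f_F(1)$ is real and sums to zero over $y(e)$, so the same is true of $c_P$.
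\end{proof}

We will cancel the terms $c_P$ along a random order. Let $\nu_2$ be the measure on $\{0,1\}$ with $\nu_2(1)=\eps$, and let $o$ have law $\nu_2^G$. List $G$ as $e=u_0,u_1,\ldots$ without repetition, in order of nondecreasing word length. Write $h\prec g$ if $o(hu_i)<o(gu_i)$ for the first $i$ at which these values differ. For $g\ne h$ there are infinitely many disjoint pairs $\{gu_i,hu_i\}$. So $\prec$ is almost surely a total order, and it depends equivariantly on $o$.

\begin{defn}
For $P\in\cP$, let $\varphi_P$ be a random function from $\F_q^{P\setminus\{e\}}\cup\{*\}$ to $\F_q$ such that $\varphi_P(*)$ is uniform and
$$\P\big(\varphi_P(y)=i\big)=\frac1q\big(1-\gamma^{-|P|}c_P(i,y)\big).$$
Here $(i,y)$ is the extension of $y$ with value $i$ at $e$. By lemma \ref{lem:expansion} these are probability distributions. We sample all of them from one uniform point of $[0,1]$ by their inverse distribution functions. There are $q^{|P|-1}+1$ distributions, each with at most $q-1$ break points, so $\varphi_P$ has at most $2q^{|P|}$ possible values.

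Put $\Gamma=\sum_{P\in\cP}\gamma^{|P|}\le\sum_{j\ge1}(\Delta^2\gamma)^j<\infty$. An {\em instruction} is the symbol ``keep'' with probability $1/(1+\Gamma)$, and is $(P,\varphi_P)$ with probability $\gamma^{|P|}/(1+\Gamma)$. Let $\nu_3$ be its law. Place independent instructions at the points of $G$, and define
$$Y'(g)=\begin{cases}
Y(g)&\text{if the instruction at $g$ is ``keep''},\\
\varphi\big((Y(gu))_{u\in P\setminus\{e\}}\big)&\text{if it is $(P,\varphi)$ and $gu\prec g$ for all $u\in P\setminus\{e\}$},\\
\varphi(*)&\text{if it is $(P,\varphi)$ and this condition fails}.
\end{cases}$$
\end{defn}

\begin{lem}\label{lem:exact}
The variables $Y'(g)$, $g\in G$, are independent and uniform on $\F_q$.
\end{lem}
\begin{proof}
Condition on $o$, which is independent of $Y$ and of the instructions. Let $\cF_g$ be the $\sigma$-algebra generated by the values of $Y$ and the instructions at all $h\prec g$. Since $\prec$ is transitive, $Y'(h)$ is $\cF_g$-measurable for $h\prec g$.

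For $i\in\F_q$, let $\Sigma_i$ be the sum of $c_P\big(i,(Y(gu))_{u\in P\setminus\{e\}}\big)$ over those $P\in\cP$ with $gu\prec g$ for all $u\in P\setminus\{e\}$. This sum converges absolutely. The process $Y$ is invariant and independent of the instructions. So (\ref{eq:expansion}) and martingale convergence give $\P(Y(g)=i\mid\cF_g)=(1+\Sigma_i)/q$. The instruction at $g$ is independent of $Y$ and $\cF_g$ together. Therefore
$$\P(Y'(g)=i\mid\cF_g)=\frac1{1+\Gamma}\Big(\frac{1+\Sigma_i}{q}+\frac{\Gamma-\Sigma_i}{q}\Big)=\frac1q.$$
Applying this to the $\prec$-largest point of a finite set $F$ shows, by induction on $|F|$, that $Y'|_F$ is uniform.
\end{proof}

\begin{prop}\label{prop:large}
Let $(L,\lambda)$ be light. There is $\alpha\in(0,1)$ such that for every $\eta>0$ there are a probability measure $\nu$ on a countable set with $Z_\alpha(\nu)\le1+\eta$ and a factor map with exponential tails from $\nu^G$ onto $\lambda^G$.
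\end{prop}
\begin{proof}
Fix $l_0$ with $\lambda(l_0)>0$. Choose $\psi:\F_q\to L$ so that each $l\ne l_0$ has exactly $\lfloor q\lambda(l)\rfloor$ preimages, and let $\lambda_q$ be the image of the uniform measure. Then $\lambda_q\to\lambda$ pointwise as $q\to\infty$. Define a probability measure $\nu_4$ on $L\sqcup\{*\}$ by
$$\nu_4(*)=\lambda(l_0)/\lambda_q(l_0)\le1,\qquad\nu_4(l)=\lambda(l)-\nu_4(*)\lambda_q(l)\in[0,\lambda(l)].$$
Let $\nu=\nu_1\times\nu_2\times\nu_3\times\nu_4$. The output at $g$ is the value of the fourth layer at $g$ if that lies in $L$, and is $\psi(Y'(g))$ otherwise. By lemma \ref{lem:exact} the output has law $\lambda^G$.

Choose $\alpha<1$ so that $Z_\alpha(\lambda)<\infty$ and $\alpha>4d(1-\alpha)$. We have
\begin{align*}
Z_\alpha(\nu_1)&\le1+\eps^\alpha q^{2(1-\alpha)},& Z_\alpha(\nu_2)&\le1+\eps^\alpha,\\
Z_\alpha(\nu_3)&\le1+2\sum_{j\ge1}(\Delta^2q\gamma^\alpha)^j,& Z_\alpha(\nu_4)&\le1+\sum_{l\in L}\nu_4(l)^\alpha.
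\end{align*}
All four bounds tend to $1$ as $\eps\to0$. For the first we use $q\le4\eps^{-2d}$, and for the last we use dominated convergence. Since $Z_\alpha$ is multiplicative, we may fix $\eps$ with $Z_\alpha(\nu)\le1+\eta$.

To compute the output at $e$, first inspect $e$. If the instruction there is ``keep'', it suffices to inspect $S$. If it is $(P,\varphi)$, inspect $P$ and then $PS$, which determines $Y|_P$. Then compare $e$ with each $h\in P\setminus\{e\}$ in turn, by examining the pairs $(o(u_i),o(hu_i))$ for $i=0,1,\ldots$ until the two values differ. This can be done with step set $E$.

Call the examination of a pair {\em new} if it involves a value of $o$ that occurred in no earlier pair. Given the instruction and the earlier pairs, a new examination ends the current comparison with probability at least $\eps$. So if $|P|=j$, the number of new examinations is stochastically dominated by a sum of $j$ independent copies of a geometric variable $X$ with parameter $\eps$. Each new examination inspects at most two further coordinates, and the other examinations inspect none. Hence
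$$\E e^{tN}\le e^{t|S|}+\sum_{j\ge1}\big(\Delta^2\gamma\,e^{t|S|}\,\E e^{2tX}\big)^j.$$
Since $\Delta^2\gamma<1$, this is finite for small $t>0$.
\end{proof}

\section{Finitary weak isomorphisms}\label{sec:weak}

Now let $G$ be any countable nonamenable group. It has a finitely generated nonamenable subgroup $H$. A procedure over $H$ can be run over $G$, where it acts separately on the left cosets of $H$. This is the coinduced map used in [Bo11]. Distinct cosets carry independent inputs, so a factor map between Bernoulli shifts over $H$ gives one over $G$, with the same bases and the same number of inspected coordinates. When constructing such maps we may therefore assume that $G$ is finitely generated.

\begin{prop}\label{prop:light}
If $\kappa$ is nontrivial and $\lambda$ is light, then there is a factor map with exponential tails from $(G,K^G,\kappa^G)$ onto $(G,L^G,\lambda^G)$.
\end{prop}
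\begin{proof}
Apply to each coordinate the indicator of a subset of $K$ with measure $p\in(0,1)$. This replaces the source by $\mu_p$. Take $\alpha$ from proposition \ref{prop:large}. Take $\eta$ from proposition \ref{prop:small}, with $k=1$ and any compact interval $I\ni p$. Proposition \ref{prop:large} now gives $\nu$ and a map $\Psi$, and the map $\Psi\circ\Xi$ of proposition \ref{prop:small} is as required. The same map works for all $p\in I$.
\end{proof}

A {\em bit array} is a family of independent fair bits indexed by $G\times\N$, with $G$ acting on the first index.

\begin{lem}\label{lem:timar}
Every nontrivial Bernoulli shift over $G$ factors onto a bit array $\beta$ in such a way that $\beta(\cdot,i)$ is a finitary factor for each $i$.
\end{lem}
\begin{proof}
By proposition \ref{prop:light} we may start from $x$ with law $\mu_{1/2}$, and there is a finitary factor map $(\Phi_0,\Phi_1)$ from $\mu_{1/2}$ onto $\mu_{1/2}\times\mu_{1/2}$. Put $\beta(\cdot,i)=\Phi_0(\Phi_1^i(x))$ for $i\ge0$. By induction, $\beta(\cdot,0),\ldots,\beta(\cdot,i-1)$ and $\Phi_1^i(x)$ are independent with law $\mu_{1/2}$. Compositions of finitary maps are finitary.
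\end{proof}

The first three theorems now follow.

\begin{proof}[Proof of theorem \ref{thm:main}]
Finite bases are light, so proposition \ref{prop:light} covers them. For a countable base $(L,\lambda)$, divide $[0,1)$ into intervals of lengths $\lambda(l)$. Let the output at $g$ be the label of the interval containing the number with binary expansion $\beta(g,\cdot)$, where $\beta$ is given by lemma \ref{lem:timar}. Almost surely, finitely many bits determine that interval.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:tails}]
Proposition \ref{prop:light} gives one direction. Conversely, suppose there is a map with exponential tails. Let $\pi$ be the law of the finite sequence of symbols seen by its procedure. Since $\lambda$ is an image of $\pi$, we have $Z_\alpha(\lambda)\le Z_\alpha(\pi)$. A sequence $\tau$ of length $n$ in the support of $\pi$ has mass $\kappa^n(\tau)$. For $\alpha>1/2$, applying the Cauchy--Schwarz inequality to the sequences of each length gives
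$$Z_\alpha(\pi)\le\sum_{n\ge0}\P(N=n)^{1/2}\,Z_{2\alpha-1}(\kappa)^{n/2}.$$
Because $\kappa$ is light, $Z_{2\alpha-1}(\kappa)\to1$ as $\alpha\to1$. So the series converges for $\alpha$ near $1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:universal}]
We may assume that $G$ is finitely generated. For each $k\ge1$ carry out the construction of section \ref{sec:small} with the markers $M_k$, with $\alpha=1/2$ and with $I_k=[\frac1{k+2},\frac{k+1}{k+2}]$. Call this {\em level $k$}, and let $U_k$, $\eta_k$ and $(\Omega_k,\omega_k)$ be the resulting objects. Choose a nontrivial two-point measure $\nu_k$ with $Z_{1/2}(\nu_k)\le1+\eta_k$. Put $(\Omega_0,\omega_0)=(L,\lambda)$. By theorem \ref{thm:main} there are finitary factor maps $\Psi_k$ from $\nu_k^G$ onto $\omega_{k-1}^G$.

Given times $t_k$, to be chosen below, consider the following rules for $k\ge1$.
\begin{itemize}
\item The process $\xi^k$ is given by formula (\ref{eq:Xi}) at level $k$, except that the allocation is stopped at time $t_k$ and each unsatisfied agent $a$ appends the word $w^k(a)$.
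\item The process $w^{k-1}$ is $\Psi_k(\xi^k)$.
\end{itemize}
Our procedure evaluates $w^0(e)$ by applying these rules recursively, asking for a value only when it is needed. It does not involve $p$.

For $j\ge1$, the {\em $j$-th truncation} uses the rules only for $k\le j$, and takes $w^j$ to be independent of $x$ with law $\omega_j^G$. In it, $w^k$ is a function of $z$, $w^j$ and the bits of $M_{k+1},\ldots,M_j$. So if $w^k$ has law $\omega_k^G$ given $z$, then it is independent of $z$ and the bits of $M_k$. By lemma \ref{lem:allocation}(2) and downward induction, $\xi^k$ has law $\nu_k^G$ and $w^{k-1}$ has law $\omega_{k-1}^G$, given $z$, for all $k\le j$. This holds for every $p\in(0,1)$ and every choice of the times.

We now choose $t_j$. Put $A_0=\{e\}$. For $k=1,\ldots,j$ choose a finite set $F_k$ such that, with $\nu_k^G$-probability at least $1-j^{-2}$, evaluating $\Psi_k$ at all points of $A_{k-1}$ inspects only $F_k$, and put $A_k=F_kU_k$. These sets depend on $j$, but not on $p$ or on the times. In the $j$-th truncation, with probability at least $1-1/j$, the evaluation of $w^0(e)$ needs the words of level $j$ only for agents in $A_j$.

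The probability that all agents of level $j$ in $A_j$ are satisfied by time $t$ is a polynomial in $p$. By lemma \ref{lem:allocation}(1) it increases to $1$ on $I_j$ as $t\to\infty$. By Dini's theorem we can choose $t_j$ so that it is at least $1-1/j$ throughout $I_j$.

Fix $p\in(0,1)$. For all large $j$ we have $p\in I_j$. Then with probability at least $1-2/j$ our procedure halts without asking for any value of $w^j$, and so agrees with the $j$-th truncation. Hence it halts almost surely. By equivariance, the law of its output on a finite set $F$ is within $2|F|/j$ of $\lambda^F$ in total variation. Letting $j\to\infty$ finishes the proof.
\end{proof}

Theorem \ref{thm:same} needs one more step, because a Borel function of real inputs need not be determined by finitely many of their binary digits. Call a process {\em discrete} if it is invariant and has a countable alphabet. Call it {\em uniform} if its coordinates are independent and uniform on $[0,1]$. If $\xi$ is discrete and $\beta$ is a bit array, a {\em bitwise factor} of $(\xi,\beta)$ is a discrete factor computed by a procedure that almost surely inspects finitely many coordinates of $\xi$ and finitely many bits of $\beta$.

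\begin{lem}\label{lem:discrete}
Let $\xi$ be discrete and let $\beta$ be an independent bit array. Let $f(\xi,V)$, for $V\in[0,1]^G$, be a block map with countable output alphabet $A$. Then there are a bitwise factor $\xi'$ of $(\xi,\beta)$, from which $\xi$ can be read coordinatewise, and block maps $h,y$ with the following property. If $V'$ is uniform and independent of $\xi'$, then $V=h(\xi',V')$ is uniform and independent of $\xi$, and $f(\xi,V)=y(\xi')$ almost surely.
\end{lem}
\begin{proof}
Let $f(\xi,V)(g)$ depend only on the coordinates in $gW$, where $W$ is finite and nonempty. Split $\beta$ into two arrays and regard each as a uniform process by binary expansion. Use the first to colour $G$ greedily: each $v$ takes the least colour not taken by the points of $vW^{-1}W$ with smaller label. In this graph of bounded degree, almost surely only finitely many decreasing paths start at any point. So the colouring is a bitwise factor. It uses finitely many colours, and the sets $vW^{-1}$ are disjoint for distinct $v$ of the same colour. From now on we include the colouring in $\xi$. Call the second uniform process $T$.

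Let $\cM$ be the space of Borel maps $[0,1]^W\to A$ modulo null sets. With the measure of the set of disagreement as distance, it is complete and separable. For $\tau=(\tau_w)_{w\in W}\in\cM^W$ and $t\in[0,1]$, let $\tau[t]\in\cM^W$ be obtained by substituting $t$ for the variable $w$ in $\tau_w$, for each $w$. We take a version that is jointly Borel in $(\tau,t)$. Let $\pi_\tau$ be the law of $\tau[t]$ for uniform $t$. By Fubini's theorem, $\tau\mapsto\pi_\tau$ is weakly continuous.

For a uniform process $V$ independent of $\xi$, we can compute $f(\xi,V)$ as follows. Give each $g$ the initial state $\sigma(g)\in\cM$ that expresses $f(\xi,V)(g)$ as a function of $(V(gw))_{w\in W}$. This state depends only on the restriction of $\xi$ to $gW$. Go through the colours in order. At each $v$ of the current colour, replace the tuple $\tau=(\sigma(vw^{-1}))_{w\in W}$ by $\tau[V(v)]$. At the end, $\sigma(g)$ is almost surely the constant $f(\xi,V)(g)$.

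We now sample these updates in a different way. Let $\bar\pi$ be the law of the tuple produced at $v=e$. Choose refining countable Borel partitions of $\cM^W$ whose cells have $\bar\pi$-null boundaries, the cells of the $n$-th having diameter at most $1/n$. Enumerate each partition. Given a probability measure $\pi$ on $\cM^W$, divide $[0,1)$ into consecutive half-open intervals whose lengths are the masses of the cells of the first partition. Subdivide these according to the second partition, and so on. A point $t$ selects nested cells, whose closures meet in one point $\varrho(\pi,t)$. For uniform $t$ this point has law $\pi$. Every endpoint of an interval is a finite sum of masses of cells. So $\varrho$ is jointly continuous at $(\pi,t)$ whenever all cells have $\pi$-null boundaries and $t$ is not an endpoint.

Let $T'$ be a further independent uniform process. At $v$, replace $\tau$ by $\tau'=\varrho(\pi_\tau,T(v))$. Then use $T'(v)$, in a fixed Borel way, to sample $V(v)$ from the conditional law of a uniform $t$ given $\tau[t]=\tau'$. Given $\xi$ and the earlier colours, the values $V(v)$ of the current colour are independent and uniform. So $V$ is uniform and independent of $\xi$, and the states are those of the computation above. Moreover $V$ is a block map of $(\xi,T,T')$, and the final states are a block map of $(\xi,T)$ alone. Say that the final state $\sigma(g)$ depends on the coordinates in $gW'$.

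By invariance, the measure $\pi_\tau$ used at any given $v$ has mean $\bar\pi$. So almost surely $\varrho$ is evaluated only at points of continuity, and the final state $\sigma(g)$ is continuous in $T|_{gW'}$ at the value that occurs. Now $f(\xi,V)(g)$ is the symbol that $\sigma(g)$ takes on more than half of $[0,1]^W$. Hence there is almost surely a least $n(g)$ such that this symbol is determined by $\xi|_{gW'}$ and the first $n(g)$ binary digits of $T$ on $gW'$.

Let $\xi'(v)$ record $\xi(v)$ and the first $\max\{n(g):v\in gW'\}$ binary digits of $T(v)$. Then $\xi'$ is a bitwise factor, and $f(\xi,V)=y(\xi')$ for a block map $y$. The unrecorded digits are independent, fair and independent of $\xi'$. To see this, fix a finite $F\subset G$ and condition on $\xi$. Treat in turn the finitely many $g$ with $gW'\cap F\ne\emptyset$, exposing digits on $gW'$ until $n(g)$ is reached. This adaptive process exposes at the points of $F$ exactly the recorded digits. So the remaining digits there are fair, independent, and independent of $\xi'|_F$. Now let $F$ increase to $G$.

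Finally, let $V'(v)\in[0,1]$ encode the unrecorded digits of $T(v)$ together with $T'(v)$. Then $V'$ is uniform and independent of $\xi'$. The pair $(\xi',V')$ determines $(\xi,T,T')$ coordinatewise, so $V=h(\xi',V')$ for a block map $h$. The asserted property depends only on the joint law of $(\xi',V')$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:same}]
Every standard probability space is a Borel image of Lebesgue measure. So we may assume that the given measure is the law of $\Phi(X)$, where $X$ is uniform and $\Phi$ is finitary. Let $F_1\subset F_2\subset\cdots$ be finite sets exhausting $G$. Put $\Phi_r(X)(g)=\Phi(X)(g)$ if the procedure at $g$ halts after inspecting only coordinates in $gF_r$, and $\Phi_r(X)(g)=*$ otherwise. Each $\Phi_r$ is a block map.

Let $\beta_1,\beta_2,\ldots$ be independent bit arrays and let $\xi_0$ be constant. We construct bitwise factors $\xi_r$ of $(\xi_{r-1},\beta_r)$, each determining its predecessor, and block maps $H_r,y_r$ with the following property. If $V$ is uniform and independent of $\xi_r$, then $H_r(\xi_r,V)$ is uniform and
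$$\Phi_i\big(H_r(\xi_r,V)\big)=y_i(\xi_i)\quad\text{almost surely, for }1\le i\le r.$$
Start with $H_0(\xi_0,V)=V$. At step $r$, apply lemma \ref{lem:discrete} to $\xi_{r-1}$, $\beta_r$ and $f=\Phi_r\circ H_{r-1}$. This gives $\xi_r$, $h$ and $y_r$, and we put $H_r(\xi_r,V')=H_{r-1}(\xi_{r-1},h(\xi_r,V'))$. The identity for $i=r$ comes from the lemma. The other assertions persist because $h(\xi_r,V')$ is uniform and independent of $\xi_{r-1}$.

It follows that $(y_r(\xi_r))_{r\ge1}$ has the same law as $(\Phi_r(X))_{r\ge1}$. Let the output at $g$ be the first value $y_r(\xi_r)(g)$ different from $*$. This process has the law of $\Phi(X)$, and each of its coordinates is almost surely computed from finitely many bits of $\beta_1,\beta_2,\ldots$. Together these arrays form one bit array, which lemma \ref{lem:timar} produces from any nontrivial Bernoulli shift.
\end{proof}

\begin{thebibliography}{HHPR07}

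\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad and R. Peralta, {\em Simple constructions of almost $k$-wise independent random variables}. Random Structures Algorithms 3 (1992).

\bibitem[Ba05]{Ba05} K. Ball, {\em Factors of independent and identically distributed processes with non-amenable group actions}. Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[Ba19]{Ba19} L. Bartholdi, {\em Amenability of groups is characterized by Myhill's theorem}, with an appendix by D. Kielak. J. Eur. Math. Soc. 21 (2019). arXiv:1605.09133.

\bibitem[Bo11]{Bo11} L. Bowen, {\em Weak isomorphisms between Bernoulli shifts}. Israel J. Math. 183 (2011). arXiv:0812.2718.

\bibitem[Bo19]{Bo19} L. Bowen, {\em Finitary random interlacements and the Gaboriau--Lyons problem}. Geom. Funct. Anal. 29 (2019). arXiv:1707.09573.

\bibitem[Do96]{Do96} R. L. Dobrushin, {\em Estimates of semi-invariants for the Ising model at low temperatures}. Amer. Math. Soc. Transl. Ser. 2, 177 (1996).

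\bibitem[DD26]{DD26} P. Dong and Z. Dong, {\em Local reflexivity and exactness for reduced $C^*$-algebras of wreath products}. arXiv:2610.34695.

\bibitem[HHPR07]{HHPR07} N. Harvey, A. E. Holroyd, Y. Peres and D. Romik, {\em Universal finitary codes with exponential tails}. Proc. Lond. Math. Soc. 94 (2007).

\bibitem[Ka90]{Ka90} S. Kalikow, {\em Random Markov processes and uniform martingales}. Israel J. Math. 71 (1990).

\bibitem[KS77]{KS77} M. Keane and M. Smorodinsky, {\em A class of finitary codes}. Israel J. Math. 26 (1977).

\bibitem[KS79]{KS79} M. Keane and M. Smorodinsky, {\em Bernoulli schemes of the same entropy are finitarily isomorphic}. Ann. of Math. 109 (1979).

\bibitem[KY76]{KY76} D. E. Knuth and A. C. Yao, {\em The complexity of nonuniform random number generation}. In Algorithms and Complexity, Academic Press, 1976.

\bibitem[KP86]{KP86} R. Koteck\'y and D. Preiss, {\em Cluster expansion for abstract polymer models}. Comm. Math. Phys. 103 (1986).

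\bibitem[MS22]{MS22} T. Meyerovitch and Y. Spinka, {\em Entropy-efficient finitary codings}. arXiv:2201.06542.

\bibitem[OW87]{OW87} D. Ornstein and B. Weiss, {\em Entropy and isomorphism theorems for actions of amenable groups}. J. Analyse Math. 48 (1987).

\bibitem[Se22]{Se22} B. Seward, {\em Bernoulli shifts with bases of equal entropy are isomorphic}. J. Mod. Dyn. 18 (2022). arXiv:1805.08279.

\bibitem[Sk56]{Sk56} A. V. Skorokhod, {\em Limit theorems for stochastic processes}. Theory Probab. Appl. 1 (1956).

\bibitem[Sp20]{Sp20} Y. Spinka, {\em Finitely dependent processes are finitary}. Ann. Probab. 48 (2020).

\bibitem[vN51]{vN51} J. von Neumann, {\em Various techniques used in connection with random digits}. Nat. Bur. Standards Appl. Math. Ser. 12 (1951).

\end{thebibliography}

\end{document}
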